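\documentclass{amsproc}
\usepackage{amsmath,amssymb,mathrsfs}
\allowdisplaybreaks
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\RN}{\mathrm{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\pg}{\succcurlyeq}
\newcommand{\sumx}{\sideset{}{^\star}\sum}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Stronger subconvexity over the Gaussian number field]{Stronger subconvexity for twisted $L$-functions on $\mathrm{GL}_3$ over the Gaussian number field}
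\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a self-dual Hecke--Maass cusp form $\pi$ for $\SL_3(\mathbb Z[i])$. For the quadratic Hecke character $\chi$ of prime conductor $q$ and an even newform $f$ of level dividing $q$, we show that
\[
L\big(\tfrac12,\pi\otimes f\otimes\chi\big)\ll \RN(q)^{6/5+\varepsilon},\qquad
L\big(\tfrac12+it,\pi\otimes\chi\big)\ll \RN(q)^{3/5+\varepsilon}.
\]
This improves the exponents $5/4$ and $5/8$ of Qi. The main step is a mean square estimate for the additive twists of $\pi$ modulo $q$ which saves $\RN(q)^{1/10}$ over the large sieve.
\end{abstract}

\maketitle

\section{Introduction}

For self-dual forms on $\GL_3$, strong subconvexity bounds can be drawn from first moments of $\GL_3\times\GL_2$ central values, because these values are nonnegative. The method was initiated by Xiaoqing Li \cite{Li} in the $t$-aspect and by Blomer \cite{Blo} for quadratic twists of prime conductor $q$, after the model of Conrey and Iwaniec \cite{CI}. Blomer obtained the exponents $5/4$ for $\GL_3\times\GL_2$ and $5/8$ for $\GL_3$, and Qi \cite{Qi} proved the same exponents over $\BQ(i)$. Without self-duality, weaker bounds are due to Munshi \cite{Mun2} and Holowinsky and Nelson \cite{HN}, and over number fields to Berta \cite{Ber}.

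The limit of the moment method is set by the second moment of $\GL_3$ $L$-functions. Using the large sieve for it, Lin, Nunes and Qi \cite{LNQ} reached $6/5$ and $3/5$ in the $t$-aspect by enlarging the $\GL_2$ family. Ganguly, Humphries, Lin and Nunes \cite{GHLN} did the same over $\BQ$ for conductors with a suitable divisor of size $q^{4/5}$; for prime $q$ their exponents are those of Blomer. In the $t$-aspect the large sieve bound has been surpassed by Pal \cite{Pal} and by Dasgupta, Leung and Young \cite{DLY}, who built on \cite{ALM}. The argument of \cite{DLY} moves a part of the conductor into the delta symbol, which cannot be done with a prime.

In this paper we go beyond the large sieve for a prime modulus, and thereby improve the main theorem of \cite{Qi}.

\subsection{Main results}
Let $\fO=\mathbb Z[i]$ and $\RN=|\ |^2$. Let $q\in\fO$ be a prime with $\RN(q)\equiv1\pmod 8$, and let $\chi$ be the quadratic Hecke character of conductor $q$ and frequency $0$. Let $f_j$ run over the Hecke--Maass newforms on $\Gamma_0(q')\backslash\mathbb H^3$, $q'\mid q$, with Laplace eigenvalue $1+4t_j^2$ and Hecke eigenvalues $\lambda_j(n)$. Fix a self-dual Hecke--Maass cusp form $\pi$ for $\SL_3(\fO)$, with Fourier coefficients $A(n_1,n_2)$ and $A(1,1)=1$. As in \cite{Qi}, for even $f_j$ put
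\[
L(s,\pi\otimes\chi)=\sum_{(n)}\frac{A(1,n)\chi(n)}{\RN(n)^s},\quad
L(s,\pi\otimes f_j\otimes\chi)=\sum_{(n_1),(n_2)}\frac{A(n_1,n_2)\lambda_j(n_2)\chi(n_2)}{\RN(n_1^2n_2)^s}.
\]

\begin{thm}\label{thm:main}
For every $\varepsilon>0$ there is $A=A(\varepsilon)$ such that, for $T\ge1$,
\begin{equation}\label{eq:main}
\sideset{}{'}\sum_{|t_j|\le T}L\big(\tfrac12,\pi\otimes f_j\otimes\chi\big)
+\int_{-T}^T\big|L\big(\tfrac12+it,\pi\otimes\chi\big)\big|^2\frac{t^2\,dt}{t^2+1}
\ll_{\varepsilon,\pi}T^A\,\RN(q)^{6/5+\varepsilon},
\end{equation}
where $\sum'$ runs over the even forms.
\end{thm}

Theorem 1.1 of \cite{Qi} is this estimate with $5/4$ in place of $6/5$. Every term is nonnegative by Lapid's theorem \cite{Lap}, and the deduction in \cite[\S1.1]{Qi} (see also \cite[\S4]{Blo}) gives the following bounds.

\begin{cor}
For even $f_j$, real $t$ and $\varepsilon>0$,
\[
L\big(\tfrac12,\pi\otimes f_j\otimes\chi\big)\ll_{\varepsilon,\pi,t_j}\RN(q)^{6/5+\varepsilon},\qquad
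L\big(\tfrac12+it,\pi\otimes\chi\big)\ll_{\varepsilon,\pi,t}\RN(q)^{3/5+\varepsilon}.
\]
\end{cor}

Write $e[z]=\exp(2\pi i\,\mathrm{Re}\,z)$ and
\[
S_w(\alpha;X)=\sum_{n\ne0}A(1,n)\,e[\alpha n]\,w(n/\sqrt X).
\]
Theorem \ref{thm:main} rests on the next result.

\begin{thm}\label{thm:var}
Let $0<\eta\le1/100$. There is $B=B(\eta,\pi)$ such that for every prime $q\in\fO$, every $1\le X\le\RN(q)^{3/2+\eta}$ and every smooth $w$ supported in $1/2\le|z|\le2$,
\[
\sumx_{a\,(\mathrm{mod}\,q)}|S_w(a/q;X)|^2\ll_{\eta,\pi}\|w\|_{C^B}^2\,X\,\RN(q)^{7/5+4\eta}.
\]
\end{thm}

At $X=\RN(q)^{3/2}$ the large sieve gives $3/2$ in place of $7/5$.

\subsection{Remarks}
To prove Theorem \ref{thm:var} we count the $a$ for which $S_w(a/q;X)$ is large. We approximate $a/q$ by fractions with factorable denominator $rp$, apply Vorono\"i summation, and use Cauchy--Schwarz with $r$ fixed. Factorable moduli were used by Munshi \cite{Mun1}, and this arrangement of Cauchy--Schwarz occurs in \cite{HN,KLMS}. The evaluation of the resulting correlation sums, and their expansion in multiplicative characters, are modelled on \cite{ALM,DLY}.

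There are two further ingredients. The first is extra cancellation in the correlation sums as $p$ varies (Lemma \ref{lem:frac}). The second deals with sparse sets of $a$, which need not have any factorable approximants. We lengthen the sum by a Hecke operator, a device familiar from the delta method (see \cite{LMS}), and show that the Hecke translates of an \emph{individual} point do have such approximants (Lemma \ref{lem:inc}). This requires a weak Gaussian substitute for Young's large sieve for rationals \cite{You}, which we prove directly (Lemma \ref{lem:sieve}).

The Lindel\"of hypothesis predicts the exponent $1$ in both theorems. We do not reach it.

\section{Preliminaries}

\subsection{General notation}
Put $Q=\RN(q)$. We assume that $Q$ is large and that all parameters are at most $Q^{O(1)}$. We write $F\pl G$ if $F\ll_\varepsilon Q^\varepsilon G$ for every $\varepsilon>0$. Implied constants may depend on $\pi$ and $\eta$. The notation $n\sim X$ means $X<|n|^2\le2X$. Primes are taken one from each class of associates, whereas $\sum_{d\mid c}$ includes all associates. A bar over a residue denotes its inverse.

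A smooth function on $\BC^\times$ is \emph{flat} if it is supported in a fixed annulus and each of its derivatives is $\pl1$. The unitary characters of $\BC^\times$ are $\xi(z)=(z/|z|)^m|z|^{it}$. We put $\langle\xi\rangle=1+|m|+|t|$ and write $d\xi$ for Haar measure. Fourier transforms on $\BC$ are taken with respect to $e[uz]$, for which $\fO$ is self-dual. We fix a Schwartz function $\omega\ge0$ with $\omega\ge1$ on the unit disc and $\widehat\omega$ supported in the unit disc.

The large sieve \cite{Hux} states that if $F,X\ge1$ and the points $\alpha$ are $F^{-1/2}$-separated in $\BC/\fO$, then
\begin{equation}\label{eq:LS}
\sum_\alpha\Big|\sum_{|n|^2\le X}a_ne[\alpha n]\Big|^2\ll(X+F)\sum_n|a_n|^2 .
\end{equation}

\subsection{Kloosterman sums}
Let $S_\psi(a,b;c)=\sum^\star_{z\,(c)}\psi(z)e[(az+b\bar z)/c]$. We omit $\psi$ when it is trivial, and put $\Kl(a,b;c)=S(a,b;c)/|c|$.

\begin{lem}\label{lem:K}
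Let $r,k\ne0$. Write $k=k_1k_2$ with $k_1\mid r^\infty$ and $(k_2,r)=1$, and put $m=k_1r$. For $x_1,x_2,\tau\in(\fO/m)^\times$ we have
\[
\sumx_{\substack{u,v\,(r)\\u-v\equiv k\,(r)}}e\Big[\frac{x_1\tau\bar u-x_2\bar\tau\bar v}r\Big]
=e\Big[\frac{\bar k_2(x_1\tau+x_2\bar\tau)}m\Big]\sum_{\psi\,(m)}\rho_\psi(x_1,x_2)\psi(\tau),
\]
where the $\rho_\psi$ are independent of $\tau$ and $\sum_\psi\max_{x_1,x_2}|\rho_\psi|\pl|r||k_1|^2$.
\end{lem}

\begin{proof}
Put $z=1-k\bar u$ modulo $m$, so that $\bar z=1+k\bar v$. Then $z$ runs over the units modulo $m$ with $z\equiv1\ (k_1)$ and $((z-1)/k_1,r)=1$, and the summand is $e[\bar k_2(x_1\tau(1-z)+x_2\bar\tau(1-\bar z))/m]$. Detect the conditions on $z$ by M\"obius inversion and characters. Apart from the stated exponential factor, we obtain
\[
\frac14\sum_{d\mid r}\frac{\mu(d)}{\varphi(k_1d)}\sum_{\psi\,(k_1d)}\psi(\bar\tau)\,S_\psi(-\bar k_2x_1,-\bar k_2x_2;m).
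\]
By twisted multiplicativity it remains to show that
\begin{equation}\label{eq:local}
S_\psi(a,b;\varpi^n)\ll\RN(\varpi)^{j/2+t},\qquad n=j+t,
\end{equation}
for a prime $\varpi\nmid ab$, $j\ge1$, $t\ge0$ and $\psi$ modulo $\varpi^{t+1}$.

For $n=1$ this is Weil's bound. For $n\ge2$, replace $z$ by $z(1+\varpi^{n-f}y)$ and average over $y$ modulo $\varpi^f$, where $1\le f\le n/2$. If $j=1$, take $f=1$. Only the roots of a quadratic congruence modulo $\varpi$ survive, so the sum is $O(\RN(\varpi)^t)$. If $j\ge2$, take $f=\min(\lfloor n/2\rfloor,j-1)$. Then $\psi$ is unaffected, and only the $O(1)$ classes with $az^2\equiv b\ (\varpi^f)$ survive. This gives $O(\RN(\varpi)^{n-f})$, which proves \eqref{eq:local} unless $t=0$ and $j$ is odd. In that case each class contributes $\RN(\varpi)^f$ times a quadratic Gauss sum modulo $\varpi$, and \eqref{eq:local} follows again.
\end{proof}

Only $\pl1$ elements $k_1\mid r^\infty$ are of size $Q^{O(1)}$. Hence
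\begin{equation}\label{eq:k1}
\sum_{0<|k|^2\le K}|k_1|^2\pl K .
\end{equation}

\section{A review of cusp forms for $\SL_3(\fO)$}

\subsection{Fourier coefficients}
We recall from \cite[\S3.3]{Qi} that $A(n_1,n_2)=A(n_2,n_1)$ is real and invariant under units, and that
\begin{equation}\label{eq:RS}
\sum_{0<|n|^2\le X}|A(n,d)|^2\ll|d|^{7/8+\varepsilon}X .
\end{equation}
For a prime $\ell$ there is the Hecke relation
\begin{equation}\label{eq:Hecke}
A(1,\ell)A(1,n)=A(1,\ell n)+A(\ell,n/\ell),
\end{equation}
the last term being absent if $\ell\nmid n$.

\begin{lem}\label{lem:amp}
For large $L$, there are $\gg_\varepsilon L^{1-\varepsilon}$ primes $\ell\sim L$ with $|A(1,\ell)|\ge1/2$.
\end{lem}

\begin{proof}
The function $L(s,\pi\times\pi)$ has a simple pole at $1$ and no zero on $\mathrm{Re}\,s=1$ \cite{Sha}. Ikehara's theorem gives $\sum_{\ell\sim L}A(1,\ell)^2=(1+o(1))L/\log L$. Higher prime powers are harmless here, because the Satake parameters are at most $\RN(\ell)^{7/32}$. So the primes in question carry at least half of this sum. Next, $\pi$ is an adjoint lift \cite{Ram}. Hence $A(1,\ell)^2-A(1,\ell)-1$ is the Hecke eigenvalue of a twisted symmetric fourth power lift, which is automorphic \cite{Kim}. Rankin--Selberg theory gives $\sum_{\ell\sim L}A(1,\ell)^4\ll L^{1+\varepsilon}$, and we conclude by Cauchy--Schwarz.
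\end{proof}

\subsection{The Vorono\"i summation formula}
Let $w\in C_c^\infty(\BC^\times)$, $Z\in\BC^\times$ and $(a,c)=1$. After rescaling, the formula of \cite[\S3.4]{Qi} reads
\begin{multline}\label{eq:Vor}
\sum_{n}A(n_1,n)e\Big[\frac{an}c\Big]w\Big(\frac nZ\Big)\\
=\frac{|Z|^2}{16|c^2n_1|^2}\sum_{d\mid cn_1}|d|^2\sum_{n\ne0}A(n,d)\,S(\bar an_1,n;cn_1/d)\,W\Big(\frac{d^2nZ}{8c^3n_1}\Big).
\end{multline}
The Hankel transform $W$ of $w$ is given by
\begin{equation}\label{eq:Hankel}
W(u)=\frac1{|u|}\int\gamma(\xi)\widetilde w(\xi)\xi(u)\,d\xi,\qquad \widetilde w(\xi)=\int w(z)\xi(z)\frac{dz}{|z|},
\end{equation}
where the gamma factor $\gamma$ has constant modulus on unitary $\xi$. It continues holomorphically to $\xi|\ |^{-2\sigma}$ for $\sigma\ge0$, and is $O_\sigma(\langle\xi\rangle^{6\sigma})$ there by Stirling's formula.

Let $w$ be flat, $(b,c)=1$, $Z\ge1$, $|\theta|^2\le Z$, and put $w_\theta(z)=w(z)e[\theta z]$. By partial integration $\widetilde{w_\theta}(\xi)$ decays rapidly beyond $\langle\xi\rangle=Q^\varepsilon\sqrt Z$. By a contour shift the Hankel transform of $w_\theta$ decays rapidly beyond $|u|^2=Q^\varepsilon Z^3$. Thus for any $Y\ge Q^\varepsilon Z^3|c|^6/X$ we have, up to a negligible error,
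\begin{equation}\label{eq:dual}
S_w\Big(\frac bc+\frac\theta{\sqrt X};X\Big)=\sqrt X\int_{\langle\xi\rangle\le Q^\varepsilon\sqrt Z}\gamma_{c,X}(\xi)\,\widetilde{w_\theta}(\xi)\sum_{d\mid c}\mathcal D_d(\xi;b,c)\,d\xi .
\end{equation}
Here $\gamma_{c,X}(\xi)\ll1$ and
\[
\mathcal D_d(\xi;b,c)=\sum_{0<|n|^2\le Y/|d|^4}a_d(n)\Kl(\bar b,n;c/d),\qquad a_d(n)=\frac{A(n,d)\xi(d^2n)}{|dn|}.
\]
By \eqref{eq:RS}, $\sum_n|a_d(n)|^2\pl1$.

\begin{lem}\label{lem:major}
Let $w$ be flat and $Z\ge1$. For each $b\in(\fO/c)^\times$ let $\Theta_b$ be a $1$-separated subset of $\{|\theta|^2\le Z\}$. Then
\[
\sumx_{b\,(c)}\ \sum_{\theta\in\Theta_b}\big|S_w\big(b/c+\theta/\sqrt X;X\big)\big|^2\pl Z|c|^2X+Z^4|c|^6 .
\]
\end{lem}

\begin{proof}
The right side of \eqref{eq:dual} is $\sqrt X\,\widehat F_b(\theta)$, where
\[
F_b(z)=\frac{w(z)}{|z|}\int_{\langle\xi\rangle\le Q^\varepsilon\sqrt Z}\gamma_{c,X}(\xi)\xi(z)\sum_{d\mid c}\mathcal D_d(\xi;b,c)\,d\xi .
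\]
As $F_b$ has bounded support, $\sum_\theta|\widehat F_b(\theta)|^2\ll\|F_b\|_2^2$. By Plancherel's theorem on $\BC^\times$ this is $\pl\sum_d\int|\mathcal D_d|^2d\xi$, over a range of measure $\pl Z$. Orthogonality in $\bar b$ and \eqref{eq:LS} give
\[
\sum_b|\mathcal D_d|^2\pl|d|^2\big(|c/d|^2+Y/|d|^4\big)\le|c|^2+Y.
\]
Take $Y=Q^\varepsilon Z^3|c|^6/X$.
\end{proof}

\section{Large values at fractions with factorable denominator}

\subsection{A bilinear form with Kloosterman fractions}

\begin{lem}\label{lem:frac}
Let $k,m$ be nonzero and coprime, let $P,H\ge1$, and suppose that $|k|^2,|m|^2,H<Q$. Let $\cG$ be a set of pairs $(p,h)$ with $p\sim P$ prime, $p\nmid km$, $0<|h|^2\le H$ and $(h,mp)=1$. If $\beta,\beta'$ are supported on $\cG$ and bounded by $1$, and
\[
\mathcal Y(h_1,h_2)=\sum_{p_1,p_2}\beta(p_1,h_1)\beta'(p_2,h_2)\,e\Big[\frac{qp_2\overline{kh_1}}{mp_1}+\frac{qp_1\overline{kh_2}}{mp_2}\Big],
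\]
then $\sum_{h_1,h_2}|\mathcal Y(h_1,h_2)|\pl P\big(|\cG|\sqrt H+H^2\big)$.
\end{lem}

\begin{proof}
Put $g(h)=\#\{p:(p,h)\in\cG\}+|\cG|/H$, so that $\sum_hg(h)\ll|\cG|$. By Cauchy--Schwarz it suffices to prove
\begin{equation}\label{eq:X}
\sum_{h_1,h_2}\frac{|\mathcal Y(h_1,h_2)|^2}{g(h_1)g(h_2)}\pl P^2\big(H+H^4/|\cG|^2\big).
\end{equation}
When the square is opened, the sums over $h_1$ and $h_2$ separate. The left side becomes $\sum_{p_1,\dots,p_4}\Psi\Psi'$, where
\[
\Psi=\sum_h\gamma_h\,e\Big[\frac{qu\,\overline{kh}}{ms}\Big],\qquad\gamma_h=\frac{\beta(p_1,h)\overline{\beta(p_3,h)}}{g(h)},
\]
and $\Psi'$ is the same with $\beta'$ for $\beta$ and with $(p_1,p_3)$, $(p_2,p_4)$ interchanged. Here $(s,u)=(p_1p_3,\,p_2p_3-p_1p_4)$ if $p_1\ne p_3$, and $(s,u)=(p_1,\,p_2-p_4)$ if $p_1=p_3$. By symmetry it is enough to bound $\sum|\Psi|^2$.

Fix $p_1,p_3$. Then $|u|\le4|s|$, and each $u$ arises from $O(P^2/|s|^2)$ pairs $(p_2,p_4)$. Insert the majorant $\omega(u/4|s|)$ and apply Poisson summation. This gives $\sum_{p_2,p_4}|\Psi|^2\ll P^2\sum|\gamma_h\gamma_{h'}|$, the last sum being over those $h,h'$ for which
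\begin{equation}\label{eq:coll}
q(h'-h)\equiv vkhh'\pmod{ms}\quad\text{for some }v\in\fO,\ |v|\le|m| .
\end{equation}
Now sum over $p_1,p_3$. The terms $h=h'$ give $O(P^2H)$ by the definition of $g$. Given $h\ne h'$, the congruence \eqref{eq:coll} modulo $m$ leaves $O(1)$ values of $v$. The number $q(h'-h)-vkhh'$ is nonzero, because the prime $q$ does not divide $vkhh'$ when $v\ne0$. As $s$ divides this number, there are $\pl1$ choices of $p_1,p_3$. Since $|\gamma_h|\le H/|\cG|$, we obtain \eqref{eq:X}.
\end{proof}

\subsection{Bilinear forms with Kloosterman sums}

\begin{lem}\label{lem:bil}
Let $Y\ge1$ and $\sum|a_n|^2\le1$. Let $\cG$ be a finite family of pairs $(c,x)$ with $x\in(\fO/c)^\times$, in which no pair occurs more than $\nu$ times. Put
\[
\mathcal B=\sum_{(c,x)\in\cG}\Big|\sum_{|n|^2\le Y}a_n\Kl(x,n;c)\Big|.
\]
\begin{enumerate}
\item If $c$ is the same for all pairs, then $\mathcal B^2\pl\nu Y|\cG|+|c||\cG|^2$.
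\item If each $c$ equals $rp$, with $r$ fixed, $p\sim P$ prime and $p\nmid r$, then $\mathcal B^2\pl\nu Y|\cG|+|r|P|\cG|^2$.
\item In case {\rm(2)}, suppose that $\cG$ is indexed by distinct pairs $(p,h)$ with $x=q\bar h$ and $0<|h|^2\le H<Q$, and that $4|r|^4P^2<QY$. Then
\[
\mathcal B^2\pl\nu Y|\cG|+|r|P^2\big(|\cG|\sqrt H+H^2\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For suitable coefficients $\beta$ of modulus one,
\[
\mathcal B^2\le\sum_n\omega(n/\sqrt Y)\Big|\sum_{\cG}\beta\,\Kl(x,n;c)\Big|^2 .
\]
Open the square and apply Poisson summation, with dual variable $k$.

Consider first the terms with the same modulus $c$, and let $n_c$ be the number of pairs with this modulus. The frequency $k=0$ contributes
\[
\frac{Y\widehat\omega(0)}{|c|^2}\sumx_{y\,(c)}\Big|\sum_x\beta\,e[x\bar y/c]\Big|^2\ll\nu Yn_c .
\]
The other frequencies satisfy $|k|^2\le|c|^2/Y$. Each gives $O(Y/|c|^2)$ times the sum in Lemma \ref{lem:K}, with modulus $c$ and $\tau=1$. By \eqref{eq:k1} they contribute $\pl|c|n_c^2$. This proves (1). These terms are also acceptable in (2), and in (3), where $n_c\ll H$.

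Now let $c_1=rp_1$ and $c_2=rp_2$ with $p_1\ne p_2$. The $n$-sum equals
\[
\frac Y{|r^2p_1p_2|}\sum_k\widehat\omega\Big(\frac{k\sqrt Y}{rp_1p_2}\Big)\mathfrak C(k),\qquad
\mathfrak C(k)=\sumx_{\substack{y_1\,(c_1),\ y_2\,(c_2)\\y_1p_2-y_2p_1\equiv k\,(rp_1p_2)}}e\Big[\frac{x_1\bar y_1}{c_1}-\frac{x_2\bar y_2}{c_2}\Big].
\]
The sum $\mathfrak C(k)$ vanishes unless $(k,p_1p_2)=1$; in particular $k\ne0$. Its factors modulo $p_1$ and $p_2$ are $e[x_1p_2\overline{kr}/p_1]$ and $e[x_2p_1\overline{kr}/p_2]$. Its factor modulo $r$ is the sum in Lemma \ref{lem:K} with $\tau=p_2\bar p_1$. Lifting $x_i$ to a unit modulo $mp_i$ and using $kr=k_2m$, we find
\begin{equation}\label{eq:C}
\mathfrak C(k)=e\Big[\frac{x_1p_2\bar k_2}{mp_1}+\frac{x_2p_1\bar k_2}{mp_2}\Big]\sum_\psi\rho_\psi(x_1,x_2)\psi(p_2\bar p_1).
\end{equation}
Moreover $|k|^2\le4|r|^2P^2/Y$, so that \eqref{eq:k1} gives
\begin{equation}\label{eq:mass}
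\frac Y{|r|^2P}\sum_k\sum_\psi\max|\rho_\psi|\pl|r|P .
\end{equation}
This proves (2).

In (3) we take the lifts $x_i=q\bar h_i$. Then $\rho_\psi$ depends on $h_1,h_2$ but not on $p_1,p_2$. Separate $p_1,p_2$ in $\widehat\omega$ by Mellin inversion, at a bounded cost. Reinstating the terms $p_1=p_2$ on the right of \eqref{eq:C} costs $\pl|r|P\cdot PH^2$. For fixed $k$ and $\psi$, absorb $\psi(p_2\bar p_1)$ and the conditions $p_i\nmid k$ into the coefficients. By hypothesis $|k_2|^2,|m|^2\le|kr|^2<Q$, so Lemma \ref{lem:frac} applies with $k_2$ in place of $k$. Together with \eqref{eq:mass} it proves (3).
\end{proof}

\subsection{The large value estimates}

\begin{prop}\label{prop:LV}
Let $P,R,X\ge1$ and $C=RP\ge X^{1/3}$. Let $\cE$ be a nonempty set of triples $(r,p,b)$ with $0<|r|^2\le R$, $p\sim P$ prime and $b\in(\fO/rp)^\times$. Suppose that for each triple $|S_w(b/rp;X)|\ge V$, where $w$ may depend on the triple but is uniformly flat. Then
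\begin{equation}\label{eq:LV1}
V^2\pl\frac{RC^3}{|\cE|}+XP\sqrt R .
\end{equation}
If in addition $X\le QC$, and each $\bar b$ is of the form $q\bar h$ with $0<|h|^2\le H<Q$, then
\begin{equation}\label{eq:LV2}
V^2\pl\frac{RC^3+XR^{3/2}P^2\sqrt H}{|\cE|}+\frac{XR^{5/2}P^2H^2}{|\cE|^2}.
\end{equation}
\end{prop}

\begin{proof}
Use \eqref{eq:dual} with $Z=1$ and $Y=8Q^\varepsilon C^3/X$. For some $\xi$ we get
\[
V|\cE|\pl\sqrt X\sum_r\mathcal B_r,\qquad\mathcal B_r=\sum_{(p,b)\in\cE_r}\sum_{d\mid rp}|\mathcal D_d(\xi;b,rp)|,
\]
up to a negligible error, where $\cE_r$ is the fibre over $r$. We claim that, in the two cases respectively,
\begin{equation}\label{eq:Br}
\mathcal B_r^2\pl Y|\cE_r|+\sqrt RP|\cE_r|^2,\qquad
\mathcal B_r^2\pl Y|\cE_r|+\sqrt RP^2\big(|\cE_r|\sqrt H+H^2\big).
\end{equation}
For the terms with $p\nmid r$ and a given $d\mid r$, this is Lemma \ref{lem:bil} (2), (3), applied with $r/d$, $Y/|d|^2$ and $|d|^2$ in place of $r$, $Y$ and $\nu$. The size condition in (3) follows from $X\le QC$.

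For the other terms, fix $p$ and $d$, and let $n_p$ be the number of $b$. Lemma \ref{lem:bil} (1) gives
\[
\sum_b|\mathcal D_d|\pl\big(Yn_p/|d|^2+|rp/d|\,n_p^2\big)^{1/2}.
\]
Hence the terms with $p\mid d$ contribute $\pl Y|\cE_r|+\sqrt R|\cE_r|^2$ to $\mathcal B_r^2$. The $O(\log Q)$ primes $p\mid r$ contribute $\pl Y|\cE_r|+\sqrt{RP}\max n_p^2$. Both amounts are acceptable, since in the second case $n_p\ll H$ and $|\cE_r|\ll PH$. This proves \eqref{eq:Br}. Finally take square roots, sum over the $O(R)$ values of $r$, and use $\sum_r|\cE_r|^{1/2}\ll(R|\cE|)^{1/2}$.
\end{proof}

\section{Construction of factorable approximants}

From here to the end of \S\ref{sec:var} we fix $\eta$ as in Theorem \ref{thm:var} and assume
\begin{equation}\label{eq:range}
Q^{7/5+\eta}\le X\le Q^{3/2+\eta},\qquad L=Q^{1/10}.
\end{equation}

\subsection{Large sets of residues}

\begin{lem}\label{lem:dense}
Let $E\subset(\fO/q)^\times$. Suppose that $P,H\ge Q^\eta$, $HP\le Q^{-\eta}R$, $RP\le Q^{9/10}$ and $|E|RPH=Q^{2+\eta}$. Then the congruence $h+arp\equiv0\ (q)$ has $\pg Q^{1+\eta}$ solutions with $a\in E$, $R/4\le|r|^2\le R$, primes $p\sim P$ and $h\sim H$, and $(h,rp)=1$.
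\end{lem}

\begin{proof}
The triple $(r,p,h)$ determines $a$, so only $\pl RP$ solutions have $h\mid rp$, and we may ignore the last condition. Count the solutions with a weight $\phi(r/\sqrt R)$, where $\phi\ge0$ is a fixed bump function on $1/2\le|z|\le1$. By Poisson summation the count is
\[
\frac RQ\sum_{a\in E}\sum_{p,h}\sum_j\widehat\phi\big(j\sqrt R/q\big)\,e\big[jh\,\overline{ap}/q\big].
\]
The term $j=0$ is $\pg|E|RPH/Q=Q^{1+\eta}$. In the rest we may assume $|j|^2\le Q^{1+\varepsilon}/R$. Apply Cauchy--Schwarz in $a$ and extend $\bar a$ to all residues. This leads to the congruence $j_1h_1p_2\equiv j_2h_2p_1\ (q)$. It is an equation because $HP\le Q^{-\eta}R$, so it has $\pl QHP/R$ solutions. The terms $j\ne0$ therefore contribute $\pl(|E|RPH)^{1/2}=Q^{1+\eta/2}$.
\end{proof}

\subsection{Lattices}
Fix $\alpha\in\BC$. For $v=(b,c)\in\BC^2$ put
\[
\|v\|^2=X^{-1/2}|c|^2+X^{1/2}|c\alpha-b|^2,\qquad\hgt(v)=\|v\|^4 .
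\]
This Hermitian form has determinant one. We call $\alpha$ \emph{minor} if $\hgt(v)>1/L$ for all nonzero $v\in\fO^2$. In the rest of this section $\alpha$ is minor, and
\[
Q^\eta\le D\le L,\qquad U=LD^3,\qquad P=LD^2 .
\]

An $\fO$-lattice in $\BC^2$ has a reduced basis $v_1,v_2$. For such a basis, $\|v_1\|\le\|v_2\|$, $\|xv_1+yv_2\|\asymp|x|\|v_1\|+|y|\|v_2\|$ and $\|v_1\|\|v_2\|\asymp|\det(v_1,v_2)|$. A vector $(b,c)\in\fO^2$ is \emph{primitive} if $(b,c)=1$. Only four primitive vectors lie on a complex line. Using a reduced basis for a rescaled form, we deduce
\begin{equation}\label{eq:prim}
\#\{(b,c)\text{ primitive}:|c|^2\le A_1,\ |c\alpha-b|^2\le A_2\}\ll1+A_1A_2 .
\end{equation}

Let $\varpi\sim M$ be prime, where $M\ge L$. A \emph{lattice of level $\varpi$} is a submodule $\Gamma\subset\fO^2$ with quotient $\fO/\varpi$. Each primitive vector lies in exactly one of them. We call $\Gamma$ \emph{good} if all its nonzero vectors have height $>64M/D$. There is an absolute constant $c_0\ge1$ such that the following hold.
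\begin{itemize}
\item[(a)] A lattice that is not good contains a primitive vector of height $\le64M/D$.
\item[(b)] A good lattice contains $\gg D$ primitive vectors of height $\le c_0MD$. It contains $O(U'/M)$ vectors of height $\le U'$ whenever $U'\ge MD$.
\end{itemize}
For (a), write a short vector as $tv$ with $v$ primitive. If $v\notin\Gamma$, then $\varpi\mid t$ and $\hgt(v)\le64/MD<1/L$, which is impossible. For (b), a reduced basis of $\Gamma$ has $\hgt(v_1)\hgt(v_2)\asymp M^2$, so $\hgt(v_2)\ll MD$. This gives the upper bound. It also gives $\gg D$ vectors $xv_1+yv_2$ of height $\le c_0MD$ with $(x,y)=1$. Those which are not primitive are $\varpi$ times a primitive vector of height $\le c_0D/M\le c_0$, and by \eqref{eq:prim} there are $O(1)$ of them.

\subsection{A large sieve inequality for lattices}

\begin{lem}\label{lem:sieve}
Let $\cJ$ be a set of $J$ good lattices $\Gamma$, of prime levels $\ell_\Gamma\sim L$. Put $\Phi=\sum_{\Gamma\in\cJ}(1_\Gamma-|\ell_\Gamma|^{-2})$. Then
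\[
\sum_{v\in\fO^2,\ 0<\hgt(v)\le c_0U}\Phi(v)^2\pl JU/D .
\]
\end{lem}

\begin{proof}
We use Fourier analysis on $\BC^2$ with the pairing $e[\det(v,\zeta)]$. The lattice $\fO^2$ is self-dual, and the dual of $\Gamma$ is $\ell_\Gamma^{-1}\Gamma$. Take a fixed radial Schwartz function $\Omega\ge0$, with $\Omega\ge1$ for $\hgt\le c_0$ and $\widehat\Omega$ supported in $\|\zeta\|\le1$. Put $\Omega_1(v)=\Omega(v/U^{1/4})$ and $\Omega_2(v)=\Omega(v/(LD)^{1/4})$. On $\fO^2$ define $f=\Omega_1\Phi$ away from $0$, and $f(0)=0$. We bound $\Sigma=\sum_vf(v)\Phi(v)$. Note that $\|f\|_2^2\ll\Sigma$ and $J\ll L^2$.

Let $\widehat f$ and $\widehat\Omega_2$ denote Fourier series on $\BC^2/\fO^2$. The frequencies of $\Phi$ lie in the set $\mathcal Z=\bigcup_\Gamma(\ell_\Gamma^{-1}\Gamma\smallsetminus\fO^2)$. By Poisson summation, $\widehat f(\zeta)=-\Omega(0)\Phi(0)\ll J$ unless $\zeta$ is within $U^{-1/4}$ of $\mathcal Z$. Also $\widehat\Omega_2$ is supported within $(LD)^{-1/4}$ of $\fO^2$, we have $\int|\widehat\Omega_2|\ll1$, and $\widehat\Omega_2(0)\ll LD$ as $\alpha$ is minor.

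Since the lattices are good, $\mathcal Z$ is at distance $>2(LD)^{-1/4}$ from $\fO^2$. For $x\in\fO$ with $0<|x|^2\le D$ we have $x\mathcal Z\subset\mathcal Z$ and $|x|U^{-1/4}\le(LD)^{-1/4}$. Hence $\widehat f(\zeta)\ll J$ whenever $\widehat\Omega_2(x\zeta)\ne0$, and also $\widehat f(0)\ll J$. Put $F(v,u)=\sum_{|x|^2\le D/4}f(v+xu)$. By Parseval,
\begin{equation}\label{eq:F}
\sum_{u,v}\Omega_2(u)|F(v,u)|^2=\sum_{x,x'}\int|\widehat f(\zeta)|^2\,\widehat\Omega_2((x-x')\zeta)\,d\zeta\ll LD^2\Sigma+D^2J^2 .
\end{equation}

As $\widehat f(0)\ll J$, we have $\Sigma=\Sigma'+O(J^2/L)$, where $\Sigma'=\sum_\Gamma\sum_{v\in\Gamma}f(v)$. By (b), choose in each $\Gamma$ a set $\mathcal U_\Gamma$ of $\asymp D$ primitive vectors of height $\le c_0LD$. Since $\Gamma$ is invariant under translation by $xu$,
\[
\Sigma'\ll D^{-2}\sum_\Gamma\sum_{u\in\mathcal U_\Gamma}\sum_{v\in\Gamma}|F(v,u)| .
\]
Up to a negligible error we may assume $\hgt(v)\le Q^\varepsilon U$, which by (b) leaves $\pl JD^4$ terms. So
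\[
\Sigma'^2\pl1+J\sum_\Gamma\sum_{u\in\mathcal U_\Gamma}\sum_{v\in\Gamma,\ \hgt(v)\le Q^\varepsilon U}|F(v,u)|^2 .
\]
Here $\ell_\Gamma$ divides $\det(v,u)$, and $\Gamma$ is determined by $\ell_\Gamma$ and $u$. Thus a pair with $\det(v,u)\ne0$ occurs $O(\log Q)$ times, and \eqref{eq:F} applies. A pair with $\det(v,u)=0$ has $v\in\fO u$ and occurs $O(L)$ times. These pairs contribute
\[
\ll LD^2\sum_{u\text{ primitive}}\ \sum_{v\in\fO u}|f(v)|^2\ll LD^2\Sigma
\]
to the triple sum, because $f(0)=0$. Altogether $\Sigma'^2\pl J(LD^2\Sigma+D^2J^2)$. Therefore $\Sigma\pl JLD^2+DJ^{3/2}+J^2/L\ll JU/D$.
\end{proof}

Let $\cV$ be the set of primitive $v=(b,c)$ such that $\hgt(v)\le c_0U$, $|c|^2\ge\sqrt{XU}/\log^3Q$, and $c$ has a prime factor $p\sim P$.

\begin{lem}\label{lem:inc}
Let $\cJ$ be any set of lattices of prime levels $\ell\sim L$, with $|\cJ|\ge Q^{\eta/2}L^2/D$. Then there are $\pg|\cJ|D^3$ pairs $(\Gamma,v)\in\cJ\times\cV$ with $v\in\Gamma$.
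\end{lem}

\begin{proof}
Nonzero vectors with $c=0$ have height at least $X$, so they play no role. For $p\sim P$ consider the lattice $\{(b,c):p\mid c\}$ of level $p$. By (a) and \eqref{eq:prim} it is good for all but $O(PD^{-1}\log Q)$ primes $p$. By (b), the good ones supply $\gg U/\log^2Q$ distinct primitive vectors of height $\le c_0U$. By \eqref{eq:prim} only $O(U/\log^3Q)$ of these violate the lower bound for $|c|$. Hence $|\cV|\pg U$.

Likewise only $O(L^2/D)$ members of $\cJ$ are not good. Discard them, and let $J\ge|\cJ|/2$ be the number of those that remain. By Cauchy--Schwarz and Lemma \ref{lem:sieve}, the number of pairs is at least
\[
\frac{|\cV|J}{2L}-O\big(Q^\varepsilon(|\cV|JU/D)^{1/2}\big).
\]
The first term dominates, because $JD/L^2\gg Q^{\eta/2}$.
\end{proof}

\section{The mean square of additive twists}\label{sec:var}

We now prove Theorem \ref{thm:var}. By the Banach--Steinhaus theorem it suffices to treat a fixed $w$, with constants depending on $w$. Write $S(\alpha)=S_w(\alpha;X)$. By \eqref{eq:LS} and \eqref{eq:RS} we may assume \eqref{eq:range}. After a dyadic decomposition it is enough to show that if $|S(a/q)|\ge V\ge1$ for all $a$ in a set $E\subset(\fO/q)^\times$, then
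\begin{equation}\label{eq:goal}
|E|V^2\pl XQ^{7/5+3\eta}.
\end{equation}

\subsection{The case $|E|\ge Q^{17/20+\eta}$}
Put $\Delta=Q^{1+\eta}/|E|$ and $K=X/Q^{7/5+\eta}$, so that $Q^\eta\le\Delta\le Q^{3/20}$ and $1\le K\le Q^{1/10}$. Choose
\[
C=\sqrt{X\Delta},\qquad P=K\Delta,\qquad R=C/P,\qquad H=QC/X .
\]
Then $RPH=Q\Delta$ and $HP/R=K\Delta^2Q^{-2/5-\eta}\le Q^{-\eta}$, and Lemma \ref{lem:dense} applies. For each of its solutions put $b=(h+arp)/q$. Then $\bar b\equiv q\bar h\ (rp)$ and
\[
\frac aq=\frac b{rp}-\frac h{qrp},\qquad X\Big|\frac h{qrp}\Big|^2\ll1 .
\]
Thus $S(a/q)=S_{w'}(b/rp;X)$ with $w'$ flat. The triple $(r,p,b)$ determines $h$, since $h$ is much smaller than $rp$. So Proposition \ref{prop:LV} applies, with $2H$ in place of $H$, to a set with $|\cE|\pg|E|\Delta$. Its two estimates give
\[
|E|V^2/X\pl X/K+\sqrt{XQK\Delta}+\min(T_1,T_2),
\]
where
\[
T_1=Q^{1+\eta}X^{1/4}K^{1/2}\Delta^{-1/4},\qquad T_2=QX^{1/4}K^{-1/2}\Delta^{3/4}.
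\]
Here $X/K=Q^{7/5+\eta}$ and $\sqrt{XQK\Delta}\le Q^{11/8+\eta}$. Finally
\[
\min(T_1,T_2)\le T_1^{3/4}T_2^{1/4}\le Q^{1+\eta}(XK)^{1/4}\le Q^{7/5+2\eta}.
\]
This proves \eqref{eq:goal}.

\subsection{The case $|E|<Q^{17/20+\eta}$}
Fix representatives for the $a\in E$.

\emph{Removal of the major arcs.} Put $C_0=\sqrt{X/L}$. If $a/q$ is not minor, then $a/q=b/c+\theta/\sqrt X$ with $(b,c)=1$, $0<|c|^2\le C_0$ and $|\theta|^2\le C_0/|c|^2$. For given $b/c$ modulo $\fO$ the $\theta$ are $1$-separated, as $X\ge Q$. By Lemma \ref{lem:major} these $a$ contribute
\[
\pl\sum_{0<|c|^2\le C_0}\big(C_0X+C_0^4/|c|^2\big)\pl X^2/L\le XQ^{7/5+\eta}
\]
to $|E|V^2$. So we may assume that $a/q$ is minor for all $a\in E$.

\emph{Amplification.} Let $\mathscr L$ be the set of primes given by Lemma \ref{lem:amp}. For $\ell\in\mathscr L$ put $S_\ell(\alpha)=S_{w_\ell}(\alpha;XL)$, where $w_\ell(z)=w(z\sqrt L/\ell)$ is flat. By \eqref{eq:Hecke},
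\begin{equation}\label{eq:amp}
A(1,\ell)S\Big(\frac aq\Big)=\frac1{|\ell|^2}\sum_{\substack{j\,(\ell)\\\ell\nmid a+jq}}S_\ell\Big(\frac{a+jq}{q\ell}\Big)+\mathcal R_\ell(a),
\end{equation}
with
\[
\mathcal R_\ell(a)=\frac1{|\ell|^2}S_\ell\Big(\frac{a\bar\ell}q\Big)+\sum_nA(\ell,n)e\Big[\frac{a\ell n}q\Big]w\Big(\frac{\ell n}{\sqrt X}\Big).
\]
Apply Lemma \ref{lem:major} with $c=q$ and $Z=1$ to the first term, and \eqref{eq:LS}, \eqref{eq:RS} to the second. We get
\[
\sumx_{a\,(q)}|\mathcal R_\ell(a)|^2\pl L^{-2}(QXL+Q^3)+(Q+X/L)X\ll XQ^{7/5+\eta}.
\]
Hence we may also discard those $a$ for which the average of $|\mathcal R_\ell(a)|$ over $\mathscr L$ exceeds $V/4$.

For the remaining $a$, take absolute values in \eqref{eq:amp} and average over $\mathscr L$. The $j$-sum must contribute at least $V/4$, of which at most half comes from the terms with $|S_\ell|<V/8$. Decompose the other terms dyadically, and shrink $E$ by a factor $O(\log Q)$. We obtain $\lambda\ge1$, and for each $a\in E$ a set $\cJ_a$ of pairs $(\ell,j)$ with $\ell\nmid a+jq$, such that
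\begin{equation}\label{eq:Ja}
|\cJ_a|\pg L^2/\lambda,\qquad\Big|S_\ell\Big(\frac{a+jq}{q\ell}\Big)\Big|\ge\frac{\lambda V}8\quad\text{for }(\ell,j)\in\cJ_a .
\end{equation}
The fractions here are reduced and distinct modulo $\fO$, so they are $(4QL^2)^{-1/2}$-separated. Note that $QL^2\le X$. Remove the dependence of $w_\ell$ on $\ell$ by Mellin inversion. Then \eqref{eq:LS} gives $|E|L^2\lambda V^2\pl(XL)^2$, which implies \eqref{eq:goal} if $\lambda\ge LQ^{-\eta}$.

\emph{Approximation.} Suppose now that $D=\lambda Q^\eta\le L$. Put $U=LD^3$, $P=LD^2$, $C=\sqrt{c_0XU}$ and $R=C/P$. For each $a\in E$ apply Lemma \ref{lem:inc} with $\alpha=a/q$ to the lattices
\[
\Gamma_{\ell,j}=\{(b,c):b+jc\equiv0\ (\ell)\},\qquad(\ell,j)\in\cJ_a .
\]
In total we get $\pg|E|L^2D^3/\lambda$ quadruples $(a,\ell,j,v)$ with $v=(b,c)\in\cV\cap\Gamma_{\ell,j}$. For each of them write $c=rp$ with $p\sim P$, so that $|r|^2\le R$, and put $b'=(b+jc)/\ell$. Then $(b',c)=1$, and
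\[
\frac{a+jq}{q\ell}-\frac{b'}c=\frac{c\alpha-b}{c\ell},\qquad XL\Big|\frac{c\alpha-b}{c\ell}\Big|^2\ll\log^3Q .
\]
So the sum in \eqref{eq:Ja} equals $S_{w'}(b'/rp;XL)$ with $w'$ flat. By the separation noted above, $b'/c$ modulo $\fO$ determines $(a,\ell,j)$. Then $c$ determines $b$, because $|c\alpha-b|<1/2$. Hence the triples $(r,p,b')$ are distinct, and \eqref{eq:LV1}, with $XL$ in place of $X$, gives
\[
\lambda^2V^2\pl\frac{X^2LD^4}{|E|L^2D^3/\lambda}+X^{5/4}L^{7/4}D^{7/4}.
\]
As $D=\lambda Q^\eta$ and $\lambda\ge1$, it follows that
\[
|E|V^2/X\pl Q^\eta X/L+Q^{7\eta/4}|E|X^{1/4}L^{7/4}\ll Q^{7/5+3\eta},
\]
because $\frac{17}{20}+\frac38+\frac7{40}=\frac75$. This proves \eqref{eq:goal}, and with it Theorem \ref{thm:var}.

\section{Setup for the first moment}

We turn to Theorem \ref{thm:main}. Let $\mathcal M$ be the left side of \eqref{eq:main}. Let $0<\eta\le10^{-3}$, and let $B=B(10\eta,\pi)$ be as in Theorem \ref{thm:var}. The convexity bound and a polynomial bound for the number of $f_j$ give $\mathcal M\ll(TQ)^{O(1)}$. So we may assume $T\le Q^\delta$, with $\delta>0$ as small as we please in terms of $\eta$. Below, the constant in $Q^{O(\eta)}$ is absolute.

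We take two results from \cite{Qi}. The first is the outcome of the approximate functional equation and the Kuznetsov formula in \cite[\S7]{Qi}. In the off-diagonal term displayed there we absorb the unit into $n_2$ and insert a smooth dyadic partition in $|n_1^2n_2|$. This gives
\begin{equation}\label{eq:setup}
\mathcal M\ll Q^{1+\eta}\big(1+\sup|\cS|/N\big),
\end{equation}
\[
\cS=\sum_{n_1,n_2}A(n_1,n_2)\chi(n_2)\,\phi\Big(\frac{|n_1^2n_2|}N\Big)\sum_{q\mid c}\frac{S(1,n_2;c)}{|c|^2}\mathcal H\Big(\frac{\sqrt{n_2}}{2c}\Big).
\]
The supremum is over $1/2\le N\le Q^{3/2+\eta}$, over weights $\phi$ on $[1,2]$ with $\phi^{(j)}\ll(\log Q)^{2j}$, and over the Bessel integrals $\mathcal H$ of \cite[\S4.2]{Qi}. These are even functions. They depend on an integer $A'$, which we may take as large as we wish, and by \cite[Lemma 4.5]{Qi} they satisfy
\begin{equation}\label{eq:H}
\mathcal H(z)\ll T^{5+\varepsilon}\min(|z|^{4A'},1/|z|).
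\end{equation}
The second result is contained in \cite[Lemma 6.8]{Qi}.

\begin{lem}\label{lem:Qi}
Fix $\varepsilon>0$ and a large $A$. There are arbitrarily large $A'$, $A''$ with the following property. Let $W(u;\Lambda)$ be the Hankel transform of $w(z;\Lambda)=\phi(|z|)\mathcal H(\Lambda\sqrt z)$, and put $\widetilde W(u;\Lambda)=e[-2u/\Lambda^2]W(u;\Lambda)$. Let
\[
Z>(T\log^2Q)^{A''}(|u|+1/|u|)(|\Lambda|+1/|\Lambda|).
\]
Then the derivatives of $\widetilde W$ of order at most $B+3$ in $\log|u|$ and $\arg u$ are $O(T^{5+\varepsilon}Z^\varepsilon/|\Lambda u|)$. Moreover, $\widetilde W\ll T^{5+\varepsilon}Z^{-A}$ if $|u|>\max(Z^\varepsilon,8|\Lambda|^3)$.
\end{lem}

Following an idea from \cite{BK}, we group the terms of $\cS$ according to $m=n_1c/q$. With $\Lambda_m=\sqrt N/2qm$,
\begin{equation}\label{eq:Sm}
\cS=\sum_{m\ne0}\frac1{|qm|^2}\sum_{n_1\mid m}|n_1|^2\sum_{n_2}A(n_1,n_2)\chi(n_2)S\Big(1,n_2;\frac{qm}{n_1}\Big)w\Big(\frac{n_1^2n_2}N;\Lambda_m\Big).
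\end{equation}
By \eqref{eq:H} we may restrict to $|\Lambda_m|\ge Q^{-\eta}$, so that
\[
|m|^2\le M:=NQ^{2\eta-1}\le Q^{1/2+3\eta}.
\]
In particular, the $m$ are distinct and invertible modulo $q$. We use Lemma \ref{lem:Qi} with $\varepsilon=\eta/100$ and $Z=Q^{20}(1+|u|)$. It shows that the range
\begin{equation}\label{eq:neg}
|u|>Q^{4\eta}|\Lambda_m|^3
\end{equation}
contributes negligibly to the sums below.

\section{The character sum and the Vorono\"i summation}

For a character $\psi$ of $(\fO/q)^\times$ let
\[
g(\chi,\psi)=\sum_{u,v\,(q)}\chi(uv(u+1)(v+1))\,\psi(uv-1).
\]
The theorem of Conrey and Iwaniec \cite[\S\S13, 14]{CI}, in the form given in \cite[\S11]{Qi}, states that $g(\chi,\psi)\ll Q$. Define $\kappa$ on $\fO/q$ by $\kappa(0)=0$ and
\[
\kappa(y)=\frac1Q\Big(1+\sum_{uv\equiv y}\chi(uv(u+1)(v+1))\Big),\qquad y\ne0 .
\]

\begin{lem}\label{lem:kappa}
We have $\kappa(1)=0$, $\sum_y\kappa(y)=1$, and for all $n$,
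\begin{equation}\label{eq:kappa}
\chi(n)S(1,n;q)=1+\sumx_{y\,(q)}\kappa(y)S(\bar y,n;q).
\end{equation}
For arbitrary complex numbers $\alpha_m$,
\begin{equation}\label{eq:kappa2}
\sumx_{a\,(q)}\Big|\sumx_{m\,(q)}\alpha_m\kappa(1-am)\Big|^2\ll\sum_m|\alpha_m|^2 .
\end{equation}
\end{lem}

\begin{proof}
Since $\chi(-1)=1$, we have $Q\kappa(1)=1+\sum_{u\ne0,-1}\chi(u)=0$. Let $\tau$ denote Gauss sums, so that $\tau(\chi)^2=Q$ and $\tau(1)=-1$. Evaluating Jacobi sums, we find that $\sum_y\kappa(y)\psi(y)$ equals $\tau(\chi\psi)^2/\tau(\psi)^2$ for $\psi\ne1$, and equals $1$ for $\psi=1$. The latter gives \eqref{eq:kappa} for $n\equiv0$. Moreover $\sum^\star_n\psi(n)S(\bar y,n;q)=\psi(y)\tau(\psi)^2$ for every $\psi$. So both sides of \eqref{eq:kappa}, summed against $\psi(n)$, give $\tau(\chi\psi)^2$. This proves \eqref{eq:kappa}. Finally,
\[
\sumx_{x\,(q)}\kappa(1-x)\psi(x)=\psi(-1)g(\chi,\psi)/Q+O(1)\ll1,
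\]
and \eqref{eq:kappa2} follows from Plancherel's theorem on $(\fO/q)^\times$.
\end{proof}

\begin{lem}\label{lem:rev}
Let $w\in C_c^\infty(\BC^\times)$ have Hankel transform $W$, and let $(b,c)=1$. Then
\[
\sum_{n_1\mid c}|n_1|^2\sum_{n_2}A(n_1,n_2)S\Big(\bar b,n_2;\frac c{n_1}\Big)w\Big(\frac{n_1^2n_2}N\Big)
=\frac{N^2}{|c|^2}\sum_{n\ne0}A(1,n)e\Big[-\frac{bn}c\Big]W\Big(\frac{nN}{8c^3}\Big).
\]
\end{lem}

\begin{proof}
Open the Kloosterman sum as $\sum^\star_xe[(\bar b\bar x+n_2x)n_1/c]$, and apply \eqref{eq:Vor} with modulus $c/n_1$ and $Z=N/n_1^2$. As $n_1$ and $x$ vary, $y=\bar xn_1$ runs four times over $\fO/c$. We obtain
\[
\frac{N^2}{4|c|^4}\sum_{d\mid c}|d|^2\sum_{n\ne0}A(n,d)W\Big(\frac{d^2nN}{8c^3}\Big)\sum_{y\,(c)}e\Big[\frac{\bar by}c\Big]S(y,n;c/d).
\]
The $y$-sum vanishes unless $d$ is a unit. For $d=1$ it equals $|c|^2e[-bn/c]$, and the four units contribute equally.
\end{proof}

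\section{Completion of the proof}

Let $b_y\equiv y\ (q)$ and $b_y\equiv1\ (m)$. For $c'=m/n_1$ we have $S(1,n;qc')=S(1,n\overline{c'}^2;q)S(\bar q^2,n;c')$ and $\chi(n)=\chi(n\overline{c'}^2)$. So \eqref{eq:kappa} yields
\[
\chi(n)S(1,n;qc')=S(\bar q^2,n;c')+\sumx_{y\,(q)}\kappa(y)S(\bar b_y,n;qc').
\]
Insert this in \eqref{eq:Sm}. In the second term, extend the sum from $n_1\mid m$ to $n_1\mid qm$ and subtract the added terms. Accordingly write $\cS=\cS_0+\cS_1-\cS_2$, up to a negligible error.

To $\cS_0$ we apply Lemma \ref{lem:rev} with $c=m$. The argument of $W$ is $u=nN/8m^3$, and $|u|\ge|q|^3N^{-1/2}|\Lambda_m|^3\ge Q^{1/2}|\Lambda_m|^3$. By \eqref{eq:neg}, $\cS_0$ is negligible.

Since $\sum_y\kappa(y)=1$, the added terms are
\[
\cS_2=\sum_m\frac1{|m|^2}\sum_{n_1\mid m}|n_1|^2\sum_{n_2}A(qn_1,n_2)S\Big(1,n_2;\frac m{n_1}\Big)w\Big(\frac{q^2n_1^2n_2}N;\Lambda_m\Big).
\]
Weil's bound, \eqref{eq:RS} and \eqref{eq:H} give $\cS_2\ll Q^{7/32+O(\eta)}M^{1/2}N^2/Q^2\ll NQ^{O(\eta)}$.

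To $\cS_1$ we apply Lemma \ref{lem:rev} with $c=qm$. Now $u=nN/8q^3m^3$ and $2u/\Lambda_m^2=n/qm$, so that
\[
e\Big[-\frac{b_yn}{qm}\Big]W(u;\Lambda_m)=e\Big[\frac{(1-y)\bar mn}q\Big]\widetilde W(u;\Lambda_m).
\]
Put $a=(1-y)\bar m$. The term $a=0$ is absent because $\kappa(1)=0$. Hence
\[
\cS_1=\sum_m\frac{N^2}{|qm|^4}\sumx_{a\,(q)}\kappa(1-am)\sum_{n\ne0}A(1,n)e\Big[\frac{an}q\Big]\widetilde W\Big(\frac{nN}{8q^3m^3};\Lambda_m\Big).
\]
Insert a dyadic partition of unity $w_0(n/\sqrt X)$, with $X\ge1$ and $w_0$ supported in $1/2\le|z|\le2$. By \eqref{eq:neg} we need only $X\le4Q^{8\eta}N\le Q^{3/2+10\eta}$. Since $N^2/(|qm|^4|\Lambda_mu|)=16\sqrt N/|n|$, Lemma \ref{lem:Qi} and Mellin inversion give
\[
\frac{N^2}{|qm|^4}\widetilde W\Big(\frac{nN}{8q^3m^3};\Lambda_m\Big)=\sqrt{\frac NX}\int\alpha_m(\xi)\,\xi\Big(\frac n{\sqrt X}\Big)d\xi,\qquad\alpha_m(\xi)\ll\frac{Q^\eta}{\langle\xi\rangle^{B+3}},
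\]
on the support of $w_0(n/\sqrt X)$. Each dyadic piece of $\cS_1$ is therefore
\[
\sqrt{\frac NX}\int\sumx_{a\,(q)}\Big(\sum_m\alpha_m(\xi)\kappa(1-am)\Big)S_{w_0\xi}(a/q;X)\,d\xi .
\]
Apply Cauchy--Schwarz in $a$, then \eqref{eq:kappa2} and Theorem \ref{thm:var} with $10\eta$ in place of $\eta$. As $\|w_0\xi\|_{C^B}\ll\langle\xi\rangle^B$, we get
\[
\cS_1\ll Q^{O(\eta)}N^{1/2}M^{1/2}Q^{7/10}\ll NQ^{1/5+O(\eta)}.
\]
By \eqref{eq:setup}, $\mathcal M\ll Q^{6/5+O(\eta)}$. Since $\eta$ is arbitrary, Theorem \ref{thm:main} follows.

\end{document}
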